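\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\MdR}{M_{\rm dR}}
\newcommand{\MB}{M_{\rm B}}
\newcommand{\MH}{M_{\rm Hod}}
\newcommand{\Mbar}{\overline{M}_{\rm dR}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\tr}{\op{tr}}

\begin{document}

\centerline{\LARGE\sf Exponential growth of monodromy}

\bigskip
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the order of growth of the Riemann--Hilbert correspondence
on a compact Riemann surface. In every rank, and uniformly over the whole
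moduli space, the logarithm of the size of the monodromy is comparable
to the algebraic size of the connection. We also show that the spectral
curve of the harmonic metric extends continuously to Simpson's
compactification of the moduli space of connections. In particular,
Dumas' growth estimate for projective structures holds for all
$SL_{n}$-opers.
\end{abstract}

\tableofcontents

\section{Introduction} \label{sec-intro}

Let $X$ be a compact Riemann surface of genus at least two. The
Riemann--Hilbert correspondence identifies the moduli space $\MdR$ of
rank $n$ holomorphic connections on $X$ with the character variety
$\MB=\op{Hom}(\pi_{1}(X),GL_{n}(\C))/\!/GL_{n}(\C)$. Both spaces are
algebraic, but the correspondence is only analytic. For $n=1$ it is
given by exponentials of periods. The problem of describing its behavior
at infinity for $n\geq 2$ was taken up by Simpson in \cite{Si91}. An
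exponential upper bound for the monodromy is elementary. The difficulty
is the lower bound: a trace of the monodromy is a sum of exponentially
large terms, and these may cancel.

Lower bounds are known in special situations. Simpson treated certain
lines of connections with diagonal leading term \cite{Si91} and, in rank
two, paths running to a generic point at infinity \cite{Si04}. Katzarkov,
Noll, Pandit and Simpson \cite{KNPS} attached a harmonic map to a
building to each ray $\nabla_{0}+t\varphi$ with smooth spectral curve,
and Mochizuki \cite{Mo} studied the parallel question for rays of Higgs
bundles. For complex projective structures on $X$, the monodromy map is
proper by Gallo, Kapovich and Marden \cite{GKM}, and Dumas \cite{Du}
proved that it grows exponentially in the square root of the Schwarzian.
For $SL_{n}$-opers properness is proved in \cite{We}. We know of no
earlier exponential lower bound which is uniform on $\MdR$ for
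$n\geq 2$, or on the space of opers for $n\geq 3$. Such a bound has to
cover the directions at infinity whose spectral curve is singular or
non-reduced.

The purpose of this note is to prove the uniform bound. Fix a finite set
$F\subset\pi_{1}(X)$ whose traces generate the coordinate ring of $\MB$.
For a connection $\nabla$ with monodromy $\rho$ put
\[
\ell(\nabla)=\log\Big(2+\max_{\gamma\in F}|\tr\rho(\gamma)|\Big).
\]
To measure $\nabla$ itself, view $\MdR$ as the fiber $\lambda=1$ of the
moduli space $\MH$ of $\lambda$-connections. The fiber $\lambda=0$
parametrizes Higgs bundles, and $\C^{*}$ acts on $\MH$ by scaling. A
{\em size function} is a continuous positive function $N$ on the
complement of the nilpotent Higgs bundles in $\MH$ such that
$N(cx)=|c|N(x)$. Size functions exist, and the ratio of any two is
bounded (see section~\ref{sec-setup}). Finally, let $\theta_{\nabla}$ be
the Higgs field of a harmonic metric for a semisimple connection
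$\nabla$.

\begin{thm} \label{thm-main}
Let $n\geq 1$ and let $N$ be a size function.
\begin{itemize}
\item[(a)] There is a constant $C$ such that
\[
C^{-1}N(\nabla)\leq\ell(\nabla)\leq C\,N(\nabla)
\qquad\text{for all }\nabla\in\MdR .
\]
\item[(b)] The map $\MH\to\bigoplus_{k=1}^{n}H^{0}(X,K_{X}^{k})$ which
sends a Higgs field $\varphi$ to $(\tr\varphi^{k})_{k}$, and sends
$\lambda\nabla$ with $\lambda\neq 0$ to
$(\tr(2\lambda\theta_{\nabla})^{k})_{k}$, is continuous.
\end{itemize}
\end{thm}

The map in (b) is a $\C^{*}$-equivariant extension of the Hitchin map.
Together with $\lambda$ it therefore defines a continuous map from
Simpson's compactification of $\MdR$ to a weighted projective space. In
other words, the spectral curve which nonabelian Hodge theory assigns to
a large connection can be read off, to leading order, from the
coefficients of the connection. As special cases we obtain Dumas'
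estimate for $SL_{n}$-opers (Corollary~\ref{cor-opers}), and the fact
that the Riemann--Hilbert correspondence carries no algebraic curve into
an algebraic curve (Corollary~\ref{cor-curves}).

Section~\ref{sec-setup} collects what we need about the moduli spaces and
about harmonic metrics. In section~\ref{sec-local} we construct explicit
local harmonic metrics for a large connection, with no assumption on the
spectral curve. These can be very far from the global harmonic metric,
and section~\ref{sec-compare} supplies the tool for dealing with this: an
inequality for the determinant of a sum of two harmonic metrics which is
insensitive to the distance between them. In section~\ref{sec-proof} we
combine the two with the maximum principle to prove the theorem and its
corollaries. Section~\ref{sec-remarks} discusses the scope of the result.

\section{Connections and harmonic metrics} \label{sec-setup}

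A $\lambda$-connection on a holomorphic bundle $E$ is an operator
$E\to E\otimes K_{X}$ which in local frames has the form
$\lambda d+A(z)dz$, with $A$ holomorphic. For $\lambda=0$ this is a Higgs
field. For $\lambda\neq 0$ it equals $\lambda\nabla$ for a connection
$\nabla$. We use the following results of Simpson on the moduli space
$\MH$ of semistable $\lambda$-connections of rank $n$ and degree zero.

\begin{itemize}
\item[(M1)] $\MH$ is the good quotient by $GL_{n}(\C)$ of a fine moduli
space $R_{\rm Hod}$ of $\lambda$-connections framed at a point. For
$\lambda\neq 0$ the closed orbits are those of the semisimple
connections. See \cite[Theorem~4.10]{Si94} and \cite[section~4]{Si97}.
\item[(M2)] Let $M^{\circ}\subset\MH$ be the complement of the nilpotent
Higgs bundles. It has a good geometric quotient
$\Mbar=M^{\circ}/\C^{*}$, which is complete and contains $\MdR$ as an
open subset. See \cite[section~11]{Si97} and also \cite{dCZ}.
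\item[(M3)] The assignment $\nabla\mapsto\theta_{\nabla}$ gives a
homeomorphism from $\MdR$ to the moduli space of Higgs bundles
\cite[section~7]{Si94}.
\end{itemize}

The action on $M^{\circ}$ has no fixed points. So over a Zariski
neighborhood of any point of $\Mbar$ there is an invertible regular
function $f$ which is homogeneous of some degree $d>0$. Patching the
functions $|f|^{1/d}$ by a partition of unity on $\Mbar$ gives a size
function. The ratio of two size functions descends to $\Mbar$ and so is
bounded. The locus $\{f=1\}$ is finite over the given neighborhood, and
hence the level set $\{N=1\}\subset M^{\circ}$ is compact. It follows that
$N$ is bounded below on $\MdR$ by a positive constant, and that the sets
$\{N\leq c\}\cap\MdR$ are compact.

We will work with the following concrete notion of convergence.

\begin{defi} \label{defi-deg}
Let $(E_{j},\nabla_{j})$ be semisimple connections of rank $n$ and let
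$\lambda_{j}\in\C^{*}$ tend to zero. We say that $\lambda_{j}\nabla_{j}$
{\em degenerates} to a Higgs bundle $(E,\varphi)$ if there are a finite
cover of $X$ by coordinate discs, and holomorphic frames of $E_{j}$ and
$E$ on these discs, with the following property. The transition matrices
of $E_{j}$ converge to those of $E$, and if
$\lambda_{j}\nabla_{j}=\lambda_{j}d+A_{j}dz$ and $\varphi=A\,dz$, then
$A_{j}\to A$. Both limits are locally uniform.
\end{defi}

\begin{lem} \label{lem-lift}
Suppose that points $x_{j}\in\MH$ with $\lambda_{j}\neq 0$ converge to a
point $x$ with $\lambda=0$. Then a subsequence has representatives which
degenerate to a representative of $x$.
\end{lem}
{\bf Proof.} Let $W$ be an affine neighborhood of $x$. Its preimage in
$R_{\rm Hod}$ is affine, so it embeds equivariantly as a closed subset of
a representation of $GL_{n}(\C)$. Fix a $U(n)$-invariant Hermitian norm on
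the representation. By Kempf--Ness theory \cite{KN,Sch}, the points of
the preimage whose norm is minimal in their orbit have closed orbits, and
they form a closed set which maps properly onto $W$. So a subsequence of
the $x_{j}$ lifts to a convergent sequence of points with closed orbits.
Local frames of the universal bundle on $R_{\rm Hod}\times X$ now provide
the frames required in Definition~\ref{defi-deg}. \hfill $\Box$

\bigskip

Next let $h$ be a Hermitian metric on a flat bundle $(E,\nabla)$. In a
local flat frame it is given by a positive Hermitian matrix function $H$,
with $|u|_{h}^{2}=u^{*}Hu$. We use local coordinates $z=x+iy$ and denote
derivatives by subscripts. The {\em speed} of $h$ is the least number $L$
such that $-LH\leq H_{\nu}\leq LH$ for every tangent vector $\nu$ of
hyperbolic length one. Note that a positive linear combination, with
constant coefficients, of metrics of speed at most $L$ has speed at most
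$L$. The {\em energy} of $h$ is
\[
\En(h)=\int_{X}\|H^{-1}H_{z}\|_{h}^{2}\,dx\,dy,
\]
where $\|\cdot\|_{h}$ is the Hilbert--Schmidt norm. The metric is {\em
harmonic} if
\begin{equation} \label{eq-harm}
\Delta H=H_{x}H^{-1}H_{x}+H_{y}H^{-1}H_{y}.
\end{equation}
In that case its Higgs field is given by $2\theta=-H^{-1}H_{z}\,dz$, and
the $k$-differentials $\tr\theta^{k}$ are holomorphic.

By the theorem of Donaldson and Corlette \cite{Do,Co} a semisimple
connection has a harmonic metric. Such a metric minimizes the energy,
because the space of positive Hermitian matrices is nonpositively curved.
For the same reason the Bochner formula of \cite{ES} and the mean value
inequality bound the square of its speed by a constant times its energy.
Thus, for a harmonic metric $h$ and any other metric $k$ on the same flat
bundle,
\begin{equation} \label{eq-speed}
\op{speed}(h)^{2}\leq C\,\En(h)\leq C\,\En(k)\leq C'\op{speed}(k)^{2},
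\end{equation}
with constants depending only on $X$ and $n$. The link between speed and
traces is the following standard fact.

\begin{lem} \label{lem-traces}
There is a constant $C=C(X,n,F)$ such that for every semisimple
$(E,\nabla)$:
\begin{itemize}
\item[(i)] if $E$ has a metric of speed $L$, then
$\ell(\nabla)\leq C(1+L)$;
\item[(ii)] $E$ has a metric of speed at most $C\ell(\nabla)$.
\end{itemize}
\end{lem}
{\bf Proof.} Parallel transport along a loop of length $d$ has norm at
most $e^{Ld/2}$. This gives (i).

For (ii) fix a finite symmetric generating set
$\gamma_{1},\ldots,\gamma_{m}$ of $\pi_{1}(X)$. The $m$-tuples of
matrices which have minimal norm in their conjugacy class form a closed
cone. The invariants of $m$-tuples are generated by the traces of
finitely many nonempty words $w$ \cite{Pr}, and by \cite{KN} these traces
have no common zero on the cone except the origin. By compactness and
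homogeneity the norm of a tuple in the cone is at most
$C\max_{w}|\tr w|^{1/|w|}$. Since $\rho$ is semisimple, the conjugacy
class of $(\rho(\gamma_{i}))_{i}$ is closed and so meets the cone. Each
$\tr\rho(w)$ is a fixed polynomial in the traces of elements of $F$. So
after conjugation we have $\|\rho(\gamma)\|\leq e^{C\ell(\nabla)|\gamma|}$
for all $\gamma$, where $\|\cdot\|$ is the operator norm and $|\gamma|$ is
the word length.

Fix a point $o$ of the universal cover of $X$ and put
\[
H(p)=\sum_{\gamma\in\pi_{1}(X)}\big(\cosh d(p,\gamma o)\big)^{-L}\,
\rho(\gamma^{-1})^{*}\rho(\gamma^{-1}).
\]
We have $|\gamma|\leq C(1+d(o,\gamma o))$, and the orbit of $o$ grows
exponentially. So for $L=C'\ell(\nabla)$ with $C'$ large the series
converges locally uniformly with all its derivatives. It satisfies
$\rho(\gamma)^{*}H(\gamma p)\rho(\gamma)=H(p)$ and hence defines a metric
on $E$. Each summand has speed at most $L$, and therefore so does the
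sum. \hfill $\Box$

\section{Local models for large connections} \label{sec-local}

In this section $\lambda_{j}\nabla_{j}$ degenerates to $(E,\varphi)$. We
put $T_{j}=1/|\lambda_{j}|$ and assume that $\lambda_{j}/|\lambda_{j}|$
converges to some $\omega\in S^{1}$.

Patch the standard metrics of the frames in Definition~\ref{defi-deg} by
a fixed partition of unity. We obtain {\em background metrics} $k_{j}$ on
$E_{j}$, whose matrices in these frames converge, with their derivatives,
to positive definite matrices. The matrix of $\nabla_{j}$ is
$\lambda_{j}^{-1}A_{j}dz$, and so
\begin{equation} \label{eq-background}
\op{speed}(k_{j})=O(T_{j}).
\end{equation}

Let $Z\subset X$ be the finite set where $\varphi$ has fewer distinct
eigenvalues than at a general point. Near a point of $X-Z$ the
eigenvalues of $\varphi$, listed with multiplicity, can be written as
$df_{1},\ldots,df_{n}$ with $f_{a}$ holomorphic. We normalize the $f_{a}$
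to vanish at the given point.

\begin{prop} \label{prop-local}
Every point of $X-Z$ has a convex coordinate neighborhood $U$ with the
following property. For large $j$ there is a flat frame of $E_{j}$ on $U$
such that the metric $v_{j}$ whose matrix in this frame is
\[
V_{j}=\op{diag}\big(e^{-2\op{Re}(f_{1}/\lambda_{j})},\ldots,
e^{-2\op{Re}(f_{n}/\lambda_{j})}\big)
\]
satisfies $e^{-o(T_{j})}k_{j}\leq v_{j}\leq e^{o(T_{j})}k_{j}$, uniformly
on $U$.
\end{prop}

The logarithms of the diagonal entries of $V_{j}$ are harmonic functions,
so $v_{j}$ satisfies \eqref{eq-harm}. Moreover
\begin{equation} \label{eq-model}
-\lambda_{j}V_{j}^{-1}(V_{j})_{z}=\op{diag}(f_{1}',\ldots,f_{n}').
\end{equation}
The first two steps of the proof are a version of Sibuya's block
diagonalization \cite{Sib}. We give the details, since our $A_{j}$ are not
assumed to depend on $\lambda_{j}$ in any regular way.

\medskip

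\noindent
{\bf Proof.} {\em Step 1. The choice of $U$.} Let the given point be
$z=0$. Near it the generalized eigenspaces of $\varphi$ form holomorphic
subbundles. After a holomorphic change of frame which is independent of
$j$, we may assume that $A$ is block diagonal, with blocks
$\xi_{p}(z)+N_{p}(z)$. Here $\xi_{p}$ is scalar, the numbers $\xi_{p}(0)$
are distinct, and $N_{p}(z)$ is nilpotent for every $z$. We still have
$A_{j}\to A$, because $\lambda_{j}\to 0$. Let $\Lambda$ be the constant
matrix with scalar blocks $\xi_{p}(0)$.

Choose an open square $U$ centered at $0$ such that, for each
$c=\xi_{p}(0)-\xi_{q}(0)$ with $p\neq q$, the function
$\op{Re}(cz/\omega)$ is nonconstant on every side. This function attains
its minimum on $\overline{U}$ at a single vertex $z_{c}$. There is then
$\kappa>0$ such that for all these $c$ and all large $j$
\begin{equation} \label{eq-cone}
\op{Re}\big(c(z-z_{c})/\lambda_{j}\big)\geq\kappa T_{j}|z-z_{c}|
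\qquad\text{for }z\in U.
\end{equation}
The same $\kappa$ works after shrinking $U$ by a homothety. Put
$\eta=\kappa/6$. A nilpotent matrix has conjugates of arbitrarily small
norm. So after a constant block diagonal change of frame, and after
shrinking $U$, we have $\|A-\Lambda\|<\eta$ on $\overline{U}$. Hence
$R_{j}=A_{j}-\Lambda$ satisfies $\|R_{j}\|\leq\eta$ for large $j$. Here
and in Step 2 we use the supremum over $U$ of the Hilbert--Schmidt norm.

\smallskip

\noindent
{\em Step 2. Separating the blocks.} Write $Y^{d}$ and $Y^{o}$ for the
block diagonal and the off-diagonal parts of a matrix $Y$. Let
${\mathcal B}$ be the Banach space of bounded holomorphic matrix functions
on $U$ with $Y^{d}=0$. The operator
$Y\mapsto\lambda_{j}Y'+[\Lambda,Y]$ has a right inverse $I_{j}$ on
${\mathcal B}$. On the block $(p,q)$ it is given by
\[
(I_{j}g)(z)=\frac{1}{\lambda_{j}}\int_{z_{c}}^{z}
e^{-c(z-\zeta)/\lambda_{j}}g(\zeta)\,d\zeta,
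\qquad c=\xi_{p}(0)-\xi_{q}(0).
\]
Integrating along the segment and using \eqref{eq-cone} we get
$\|I_{j}\|\leq 1/\kappa$. Consider the map
\[
\Theta_{j}(Y)=I_{j}\big(-(R_{j}+R_{j}Y)^{o}+Y(R_{j}+R_{j}Y)^{d}\big).
\]
On the ball $\|Y\|\leq 1/2$ its norm is at most $9\eta/(4\kappa)<1/2$, and
its Lipschitz constant is at most $3\eta/\kappa=1/2$. So it has a fixed
point $Y_{j}$ in this ball, and
\[
\|Y_{j}\|\leq 2\|\Theta_{j}(0)\|\leq 2\|R_{j}^{o}\|/\kappa\to 0,
\]
because $A$ is block diagonal. Put $G_{j}=1+Y_{j}$ and
$B_{j}=\Lambda+(R_{j}+R_{j}Y_{j})^{d}$. The fixed point equation gives
$\lambda_{j}G_{j}'+A_{j}G_{j}=G_{j}B_{j}$. Thus in the frame $G_{j}$ we
have $\lambda_{j}\nabla_{j}=\lambda_{j}d+B_{j}dz$, where $B_{j}$ is block
diagonal and $B_{j}\to A$ uniformly on $U$.

\smallskip

\noindent
{\em Step 3. Growth inside a block.} Order the eigenvalues according to
the blocks and put $D=\op{diag}(f_{1},\ldots,f_{n})$. Then $D$ is scalar
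on each block, and $B_{j}-D'$ converges uniformly to the matrix $A-D'$,
which is nilpotent at each point of $\overline{U}$. Let $W_{j}$ be the
block diagonal solution of
\[
\lambda_{j}W_{j}'+(B_{j}-D')W_{j}=0,\qquad W_{j}(0)=1 .
\]
Fix $\varepsilon>0$. For each point of $\overline{U}$ there is a norm on
$\C^{n}$ in which $A-D'$ has operator norm less than $\varepsilon/2$ near
that point. Finitely many such neighborhoods cover $\overline{U}$. So every
segment in $U$ can be cut into a bounded number of pieces, on each of
which $B_{j}-D'$ has norm at most $\varepsilon$, for large $j$, in one of
finitely many norms. Gronwall's inequality gives
\[
\|W_{j}^{\pm 1}\|\leq C_{\varepsilon}\,e^{\varepsilon T_{j}\op{diam}U}.
\]
As $\varepsilon$ is arbitrary, $\|W_{j}^{\pm 1}\|\leq e^{o(T_{j})}$.

The columns of $G_{j}W_{j}e^{-D/\lambda_{j}}$ form a flat frame. The
metric with matrix $V_{j}$ in this frame is the one for which the columns
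of $G_{j}W_{j}$ are orthonormal. Since $G_{j}^{\pm 1}$ is bounded, this
metric agrees with $k_{j}$ up to a factor $e^{o(T_{j})}$. \hfill $\Box$

\section{Comparing two harmonic metrics} \label{sec-compare}

Let $H$ and $V$ be two solutions of \eqref{eq-harm} on a domain in $\C$.
The endomorphism $S=V^{-1}H$ is positive and self-adjoint for $V$, and
$S^{1/2}$ is an isometry from $(\C^{n},H)$ to $(\C^{n},V)$. Let
$\mu_{1}\geq\ldots\geq\mu_{n}$ be the logarithms of the eigenvalues of $S$.

\begin{defi} \label{defi-delta}
The {\em discrepancy} of $H$ and $V$ is the function $\delta\geq 0$ given
by
\[
\delta^{2}=\sum_{\nu=x,y}
\big\|S^{1/2}(H^{-1}H_{\nu})S^{-1/2}-V^{-1}V_{\nu}\big\|_{V}^{2}.
\]
\end{defi}

Where $\delta$ is small, the two Higgs fields are nearly conjugate. It is
classical that the distance between two harmonic metrics is subharmonic.
We need a subharmonic quantity which controls $\delta$ even when the
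$\mu_{a}$ are huge and of different orders of magnitude. The idea of
testing against bounded monotone functions of $S$ goes back to Uhlenbeck
and Yau \cite{UY} and to Simpson \cite{Si88}. For our purpose it takes the
following form.

\begin{lem} \label{lem-det}
For every $s\in\R$ the function $u_{s}=\log\det(S+e^{s})$ is subharmonic.
At a point where a measurable set $J\subset\R$ contains all the intervals
$[\mu_{a}-1,\mu_{a}+1]$ we have
\[
\delta^{2}\leq 10\int_{J}\Delta u_{s}\,ds .
\]
\end{lem}
{\bf Proof.} Put $K=e^{s}V$ and $M=H+K$. By \eqref{eq-harm} the function
$\log\det V$ is harmonic, so $\Delta u_{s}=\Delta\log\det M$. Using
\eqref{eq-harm} for $H$ and $K$ we get
\[
\Delta u_{s}=\sum_{\nu=x,y}\tr\Big(M^{-1}\big(H_{\nu}H^{-1}H_{\nu}
+K_{\nu}K^{-1}K_{\nu}-M_{\nu}M^{-1}M_{\nu}\big)\Big).
\]
Fix $\nu$, and put $\beta=K^{-1}K_{\nu}=V^{-1}V_{\nu}$ and
$\tau=H^{-1}H_{\nu}-\beta$. Then $M_{\nu}=M\beta+H\tau$, and the inner
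bracket equals
\[
(\beta+\tau)^{*}H(\beta+\tau)+\beta^{*}K\beta
-(M\beta+H\tau)^{*}M^{-1}(M\beta+H\tau)=\tau^{*}(H-HM^{-1}H)\tau .
\]
After a constant change of frame we may assume that $V=1$ and
$H=\op{diag}(e^{\mu_{a}})$ at the given point. Put
$p_{a}=e^{\mu_{a}}/(e^{\mu_{a}}+e^{s})$. The contribution of $\nu$ to
$\Delta u_{s}$ is then
\begin{equation} \label{eq-sum}
\sum_{a,b}p_{a}(1-p_{b})|\tau_{ab}|^{2}\geq 0 .
\end{equation}
This proves the first assertion.

Consider the Hermitian matrices $P=H^{-1/2}H_{\nu}H^{-1/2}$ and
$Q=V_{\nu}$. The contribution of $\nu$ to $\delta^{2}$ is $\|P-Q\|^{2}$,
and $\tau_{ab}=e^{(\mu_{b}-\mu_{a})/2}P_{ab}-Q_{ab}$. Let $a<b$ and
$r=e^{(\mu_{b}-\mu_{a})/2}$. We have
$p_{b}(1-p_{a})=r^{2}p_{a}(1-p_{b})$, so the terms $(a,b)$ and $(b,a)$ of
\eqref{eq-sum} add up to
\[
p_{a}(1-p_{b})\big(|rP_{ab}-Q_{ab}|^{2}+|P_{ab}-rQ_{ab}|^{2}\big)
\geq\frac{1}{2}\,p_{a}(1-p_{a})\,|P_{ab}-Q_{ab}|^{2}.
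\]
Here we used that $p_{b}\leq p_{a}$, and that the two numbers inside the
absolute values have sum $(1+r)(P_{ab}-Q_{ab})$. The term $(a,a)$ equals
$p_{a}(1-p_{a})|P_{aa}-Q_{aa}|^{2}$. Finally,
\[
\int_{\mu_{a}-1}^{\mu_{a}+1}p_{a}(1-p_{a})\,ds=\tanh\frac{1}{2}>\frac{2}{5}.
\]
Since $P$ and $Q$ do not depend on $s$, the integral of \eqref{eq-sum} over
$J$ is at least $\|P-Q\|^{2}/10$. It remains to sum over $\nu$.
\hfill $\Box$

\section{The proof of Theorem~\ref{thm-main}} \label{sec-proof}

Both parts of the theorem will follow from the next statement. No
stability or genericity is required of $(E,\varphi)$.

\begin{prop} \label{prop-main}
Suppose that $\lambda_{j}\nabla_{j}$ degenerates to $(E,\varphi)$. Let
$h_{j}$ be a harmonic metric for $\nabla_{j}$, with Higgs field
$\theta_{j}$. Then:
\begin{itemize}
\item[(i)] $\tr(2\lambda_{j}\theta_{j})^{k}\to\tr\varphi^{k}$ in
$H^{0}(X,K_{X}^{k})$ for every $k\geq 1$;
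\item[(ii)] ${\displaystyle |\lambda_{j}|^{2}\En(h_{j})\to
\int_{X}\sum_{a=1}^{n}|f_{a}'|^{2}\,dx\,dy}$, where the $f_{a}'dz$ are the
eigenvalues of $\varphi$.
\end{itemize}
\end{prop}
{\bf Proof.} It is enough to show that every subsequence has a further
subsequence along which (i) and (ii) hold. So we may assume that
$\lambda_{j}/|\lambda_{j}|$ converges, and use the notation of
section~\ref{sec-local}. By \eqref{eq-speed} and \eqref{eq-background} both
$h_{j}$ and $k_{j}$ have speed $O(T_{j})$.

For $s\in\R$ consider the globally defined function
\[
g_{j,s}=\log\frac{\det(h_{j}+e^{s}k_{j})}{\det k_{j}}\colon X\to\R .
\]
The metric $h_{j}+e^{s}k_{j}$ has speed $O(T_{j})$ uniformly in $s$. Hence
$g_{j,s}$ is Lipschitz with constant $O(T_{j})$, uniformly in $s$.

Let $U$ and $v_{j}$ be as in Proposition~\ref{prop-local}. Let $u_{j,s}$,
$\delta_{j}$, $S_{j}$ and $\mu_{j,a}$ be the functions which
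section~\ref{sec-compare} attaches to the harmonic metrics $h_{j}$ and
$v_{j}$ on $U$. The function $u_{j,s}$ is obtained from $g_{j,s}$ by
replacing $k_{j}$ with $v_{j}$. Since the determinant is monotone on
positive Hermitian matrices, Proposition~\ref{prop-local} gives
\begin{equation} \label{eq-close}
\sup_{s\in\R}\,\sup_{U}|g_{j,s}-u_{j,s}|=o(T_{j}).
\end{equation}

We claim that
\begin{equation} \label{eq-osc}
\sup_{s\in\R}\Big(\max_{X}g_{j,s}-\min_{X}g_{j,s}\Big)=o(T_{j}).
\end{equation}
If not, then by the Arzel\`{a}--Ascoli theorem there are a subsequence and
numbers $s_{j}$ such that $(g_{j,s_{j}}-\min_{X}g_{j,s_{j}})/T_{j}$
converges uniformly to a nonconstant continuous function $g$. By
\eqref{eq-close} and Lemma~\ref{lem-det}, near each point of $X-Z$ the
function $g$ is a uniform limit of subharmonic functions. So $g$ is
subharmonic on $X-Z$. Being continuous, it is subharmonic across the
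finite set $Z$ as well. Since $X$ is compact, $g$ is constant. This
contradiction proves \eqref{eq-osc}.

Now fix $U$, a point $z_{0}\in U$, and a smooth function $\chi\geq 0$ with
compact support in $U$. By \eqref{eq-close} and \eqref{eq-osc},
\begin{equation} \label{eq-mass}
\int_{U}\chi\,\Delta u_{j,s}
=\int_{U}(\Delta\chi)\big(u_{j,s}-g_{j,s}(z_{0})\big)=o(T_{j})
\end{equation}
uniformly in $s$. Both $h_{j}$ and $v_{j}$ have speed $O(T_{j})$ on the
convex set $U$. By the min--max principle each $\mu_{j,a}$ therefore
varies by $O(T_{j})$ on $U$. So there is a union $J_{j}$ of $n$ intervals,
of total length $O(T_{j})$, which contains
$[\mu_{j,a}(z)-1,\mu_{j,a}(z)+1]$ for all $a$ and all $z\in U$. We know
nothing about the position of these intervals, but this does not matter
because \eqref{eq-mass} is uniform in $s$. Lemma~\ref{lem-det} gives
\[
\int_{U}\chi\,\delta_{j}^{2}\leq
10\int_{J_{j}}\Big(\int_{U}\chi\,\Delta u_{j,s}\Big)ds=o(T_{j}^{2}).
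\]
Thus $|\lambda_{j}|\delta_{j}\to 0$ in $L^{2}_{\rm loc}(U)$. The speed
bounds also show that $|\lambda_{j}|\delta_{j}$ is uniformly bounded.

Write $\theta_{j}=\vartheta_{j}dz$ on $U$, and rescale the flat frame of
Proposition~\ref{prop-local} to be orthonormal for $v_{j}$. By
\eqref{eq-model} and Definition~\ref{defi-delta}, in this frame
\[
\big\|S_{j}^{1/2}(2\lambda_{j}\vartheta_{j})S_{j}^{-1/2}
-\op{diag}(f_{1}',\ldots,f_{n}')\big\|\leq|\lambda_{j}|\delta_{j}.
\]
Hence $\tr(2\lambda_{j}\theta_{j})^{k}\to\tr\varphi^{k}$ in
$L^{2}_{\rm loc}(U)$. The $L^{2}$ norm over a small disc is a norm on the
finite dimensional space $H^{0}(X,K_{X}^{k})$, and (i) follows. Since
$S_{j}^{1/2}$ is an isometry, we also get
$\|2\lambda_{j}\vartheta_{j}\|_{h_{j}}^{2}\to\sum_{a}|f_{a}'|^{2}$ in
$L^{1}_{\rm loc}(U)$. The sets $U$ cover $X-Z$, and these densities are
uniformly bounded on $X$. This proves (ii). \hfill $\Box$

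\bigskip

We turn to Theorem~\ref{thm-main}, beginning with (b). The map in question
is continuous on the open set $\{\lambda\neq 0\}\cong\MdR\times\C^{*}$ by
(M3). Its restriction to $\{\lambda=0\}$ is the Hitchin map, which is
algebraic. It remains to consider sequences with $\lambda_{j}\neq 0$ which
converge to a point with $\lambda=0$. For these we apply
Lemma~\ref{lem-lift} and Proposition~\ref{prop-main}(i) to an arbitrary
subsequence.

Suppose now that (a) fails. Then there are semisimple connections
$\nabla_{j}$ for which $\ell(\nabla_{j})/N(\nabla_{j})$ tends to $0$ or to
$\infty$. This ratio is a continuous positive function on $\MdR$, and the
sublevel sets of $N$ in $\MdR$ are compact. So $T_{j}=N(\nabla_{j})$ tends
to infinity. Put $\lambda_{j}=1/T_{j}$. The points $\lambda_{j}\nabla_{j}$
lie in the compact set $\{N=1\}\subset M^{\circ}$. By Lemma~\ref{lem-lift}
we may assume that they degenerate to a Higgs bundle $(E,\varphi)$ which is
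not nilpotent.

By \eqref{eq-background} and Lemma~\ref{lem-traces}(i) we have
$\ell(\nabla_{j})=O(T_{j})$. On the other hand, the limit in
Proposition~\ref{prop-main}(ii) is positive. So by \eqref{eq-speed} and
Lemma~\ref{lem-traces}(ii) there is $c>0$ such that
\[
c\,T_{j}^{2}\leq\En(h_{j})\leq C\,\ell(\nabla_{j})^{2}
\]
for large $j$. These two bounds contradict the choice of the
$\nabla_{j}$, and the proof of Theorem~\ref{thm-main} is complete.
\hfill $\Box$

\bigskip

For the first application we recall the explicit form of $SL_{n}$-opers
\cite{BD,DFKMMN}. Fix a projective structure and a square root of $K_{X}$.
Let $e_{-}$ and $e_{+}$ be the lower and upper triangular nilpotent
elements of the standard principal ${\mathfrak s}{\mathfrak l}_{2}$ in
${\mathfrak s}{\mathfrak l}_{n}$. The opers are parametrized by
$q=(q_{2},\ldots,q_{n})$ with $q_{k}\in H^{0}(X,K_{X}^{k})$. In projective
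coordinates they are
\[
\nabla_{q}=d+\varphi_{q},\qquad
\varphi_{q}=\Big(e_{-}+\sum_{k=2}^{n}q_{k}(z)e_{+}^{k-1}\Big)dz,
\]
with upper triangular transition matrices which do not depend on $q$.
These connections are irreducible. If the transition matrices are replaced
by their diagonal parts, the $\varphi_{q}$ become the Higgs fields of the
Hitchin section, and $\varphi_{q}$ is nilpotent only for $q=0$. Choose
norms on the spaces $H^{0}(X,K_{X}^{k})$ and put
$|q|=\sum_{k}\|q_{k}\|^{1/k}$.

\begin{corr} \label{cor-opers}
There is a constant $C$ such that for all $q$
\[
C^{-1}(1+|q|)\leq\ell(\nabla_{q})\leq C(1+|q|).
\]
Moreover $\tr(2\theta_{\nabla_{q}})^{k}=\tr\varphi_{q}^{k}+o(|q|^{k})$
uniformly as $|q|\to\infty$.
\end{corr}
{\bf Proof.} Write $\lambda\cdot q=(\lambda^{k}q_{k})_{k}$. Conjugation by
$\op{diag}(\lambda^{n-1},\ldots,\lambda,1)$ turns $\lambda\nabla_{q}$ into
$\lambda d+\varphi_{\lambda\cdot q}$. It multiplies the entries of the
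transition matrices above the diagonal by positive powers of $\lambda$. Let
$|q^{(j)}|\to\infty$ and put $\lambda_{j}=1/|q^{(j)}|$. Along a subsequence
$\lambda_{j}\cdot q^{(j)}$ converges to some $q$ with $|q|=1$. Then
$\lambda_{j}\nabla_{q^{(j)}}$ degenerates to the non-nilpotent Higgs field
$\varphi_{q}$. The first assertion now follows exactly as in the proof of
Theorem~\ref{thm-main}(a). The second follows from
Proposition~\ref{prop-main}(i), since
$\tr\varphi_{\lambda\cdot q}^{k}=\lambda^{k}\tr\varphi_{q}^{k}$.
\hfill $\Box$

\medskip

For $n=2$ the first assertion is the estimate of Dumas \cite{Du}. Our
second application concerns arbitrary algebraic families.

\begin{corr} \label{cor-curves}
Let $B\subset\MdR$ be a closed irreducible algebraic curve, and let $t$ be a
local parameter at a point at infinity of its normalization. Then there
are a rational number $\alpha>0$ and a constant $C$ such that
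\[
C^{-1}|t|^{-\alpha}\leq\ell(\nabla_{t})\leq C|t|^{-\alpha}
\]
for all small $t\neq 0$. The image of $B$ in $\MB$ is not contained in any
algebraic curve.
\end{corr}
{\bf Proof.} As $t\to 0$ the point $\nabla_{t}$ leaves every compact subset
of $\MdR$, so $N(\nabla_{t})\to\infty$. By (M2) it has a limit in $\Mbar$.
Near this limit $N$ is comparable to $|f|^{1/d}$, with $f$ and $d$ as in
section~\ref{sec-setup}. The restriction of $f$ to $B$ is a rational
function, which must have a pole of some order $m>0$ at $t=0$. So
Theorem~\ref{thm-main}(a) gives the estimate with $\alpha=m/d$.

The image of $B$ is a closed irreducible analytic curve in the affine
variety $\MB$. In particular $B$ is not compact, and so it has a point at
infinity. If the image lay in an algebraic curve, it would be a component
of that curve. The normalizations of $B$ and of its image would then be
biholomorphic algebraic curves. A biholomorphism between such curves
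extends over the punctures, so all traces would be rational functions on
$B$. This gives $\ell(\nabla_{t})=O(\log(1/|t|))$, contrary to the
estimate. \hfill $\Box$

\section{Concluding remarks} \label{sec-remarks}

We end with three comments on how far Theorem~\ref{thm-main} can be taken.

\bigskip

\noindent
{\bf (i)} The Higgs bundle itself need not converge.

Part (b) of the theorem is a statement about spectral curves, and the
analogous statement about Higgs bundles is false already for $n=1$. Let
$\alpha\neq 0$ be a holomorphic one-form and let $\nabla_{t}=d+t\alpha$ on
the trivial bundle, with $t\to+\infty$. The constant metric is harmonic
and $2\theta=t\alpha$. But the holomorphic structure of the corresponding
Higgs bundle is $\bar{\partial}-t\bar{\alpha}/2$. It moves linearly in the
Jacobian and has no limit.

\bigskip

\noindent
{\bf (ii)} Varieties of higher dimension.

Definition~\ref{defi-deg} makes sense for flat connections on any smooth
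projective variety $Y$, and Proposition~\ref{prop-main}(i) remains true
there. Indeed, a harmonic metric on $Y$ is pluriharmonic \cite{Co}, so it
restricts to a harmonic metric on every smooth curve in $Y$. Every tangent
vector is tangent to a smooth curve of genus at least two. Hence the finite
dimensional space $H^{0}(Y,\op{Sym}^{k}\Omega^{1}_{Y})$ injects into the
sum of the spaces of $k$-differentials of finitely many such curves, and we
can apply the proposition to each of them.

\bigskip

\noindent
{\bf (iii)} Rates of convergence and connections with poles.

Our argument uses compactness, so it gives neither a value for the constant
in Theorem~\ref{thm-main}(a) nor a rate in Proposition~\ref{prop-main}. We
have also not treated connections with poles. Sections~\ref{sec-local} and
\ref{sec-compare} are local and apply to them away from the poles. What is
missing is control of the harmonic metric and of the functions $g_{j,s}$
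near the poles.

\end{document}
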